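# Propagation of smallness for gradients at codimension two, for equations with Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** For elliptic equations with Lipschitz coefficients, we prove that smallness of the gradient propagates, with a Hölder estimate, from every set of positive $(n-2+\delta)$-dimensional Hausdorff content. This answers a question of Logunov and Malinnikova. In fact, positive content for the gauge $r^{n-2}\exp(-(\log\log\frac1r)^p)$ suffices when $p>5$, so sets of dimension exactly $n-2$ are allowed. For $p=1$ the statement is false.

## 1. Introduction

Let $n\ge2$ and let $u$ be a real weak solution of
$$\operatorname{div}(A\nabla u)+b\cdot\nabla u=0\quad\text{in }B_1\subset\mathbb R^n,\tag{1}$$
where $A$ is symmetric, $\Lambda^{-1}\mathrm{Id}\le A\le\Lambda\,\mathrm{Id}$, and $\|\nabla A\|_\infty+\|b\|_\infty\le\Lambda$. We assume $\nabla u$ is bounded. We ask for which sets $E\subset B_{1/2}$ the estimate
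$$\sup_{B_{1/2}}|\nabla u|\le C\Big(\sup_E|\nabla u|\Big)^{\alpha}\Big(\sup_{B_1}|\nabla u|\Big)^{1-\alpha}\tag{2}$$
holds with $C,\alpha>0$ independent of $u$.

For a gauge $\Phi$, let $\mathcal H^\Phi_\infty(E)$ be the infimum of $\sum\Phi(r_j)$ over covers of $E$ by balls of radii $r_j\le1/e$. For $\Phi(r)=r^s$ we write $\mathcal H^s_\infty$. Put
$$\Phi_p(r)=r^{n-2}\exp\big(-(\log\log\tfrac1r)^p\big).$$

### Previous results

- For Lipschitz $A$ and $b=0$, Logunov and Malinnikova [LM] proved (2) for sets of dimension greater than $n-1-c_n$, with a small $c_n>0$. Their Question 1 asks whether positive $\mathcal H_\infty^{n-2+\delta}$ suffices for every $\delta>0$.
- In the plane the answer is yes, by Zhu [Z]; see also Foster [F].
- For harmonic functions, Malinnikova [M] treated sets $E$ in a hyperplane. Foster and Gallegos [FG] treated all sets of positive $\mathcal H_\infty^{n-2+\delta}$. Their proof uses analyticity. For Lipschitz coefficients they obtain only the modulus $\exp(-c(\log\frac1\epsilon)^{1/3})$ in place of $\epsilon^\alpha$.
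- Xie [X] proved a Remez inequality with logarithmic gauges for real-analytic functions. It is finer than our result when $u$ is harmonic and $E$ lies in a hyperplane, but it does not reach general sets near codimension two.

The recent critical set bounds [SZ, FGJW] also concern the analytic setting. To my knowledge, for $n\ge3$ the question of [LM] was open even for $C^\infty$ coefficients.

### New results

**Theorem 1.** *Let $E\subset B_{1/2}$ and $m>0$.*

**(a)** *If $0<\delta\le2$ and $\mathcal H_\infty^{n-2+\delta}(E)\ge m$, then every solution of (1) satisfies (2) with $C=e$ and*
$$\alpha=\frac{c(n,\Lambda)\,\delta}{\log^5(6/\delta)+\log^+(1/m)}.$$

**(b)** *If $p>5$ and $\mathcal H_\infty^{\Phi_p}(E)\ge m$, then every solution of (1) satisfies (2) with $C=e$ and $\alpha=\alpha(n,\Lambda,p,m)>0$.*

**(c)** *There is a compact $E$ with $\mathcal H^{\Phi_1}_\infty(E)>0$ for which (2) fails for harmonic functions, whatever $C$ and $\alpha>0$ are.*

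Part (a) answers the question of [LM]. Part (b) covers compact sets of dimension exactly $n-2$, so it improves [FG] even for the Laplacian. The range $1<p\le5$ is left open.

Parts (a) and (b) follow from a Cartan-type covering theorem.

**Theorem 2.** *There are $C_*,k_0$, depending only on $n,\Lambda$, with the following property. Let $u$ be a nonconstant solution of (1) with $\sup_{B_1}|\nabla u|=1$, and put $\mathcal D=1-\log\sup_{B_{1/2}}|\nabla u|$. Then there are sets $F_k$, $k\ge k_0$, such that:*

1. *$F_k$ is covered by at most $\exp((n-2)k+C_*\log^5k)$ balls of radius $e^{-k}$;*
2. *for every $j\ge k_0$, we have $|\nabla u|\ge e^{-C_*j\mathcal D}$ on $B_{1/2}\setminus\bigcup_{k\ge j}F_k$.*

The number of balls does not depend on $\mathcal D$.

### Method and conventions

We show that any $n$ points at which the frequency is nearly constant across scales lie close to an $(n-2)$-plane, uniformly in the size of the frequency. This combines the cone splitting of [CNV, NV1] with the viewpoint of Logunov's simplex lemma [L]. The hyperplane lemma used in [LM, FG] is replaced by a Carleman estimate of Hörmander's type [H] for a small perturbation of $\log|z|$. We then sum the squared errors over scales, as in the Reifenberg theory of [NV2], using entropy along the heat flow.

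Constants $C,c$ and $O(\cdot)$ depend only on $n,\Lambda$. In Sections 2, 4 and 6, $u$ and $\mathcal D$ are as in Theorem 2.

Solutions lie in $W^{2,q}_{\rm loc}$ for all $q<\infty$, and we use the standard interior $W^{2,q}$ and $C^1$ estimates [GT, Ch. 8–9]. We write $Xf=X\cdot\nabla f$. For a Lipschitz symmetric matrix $a$ and a Lipschitz field $X$, Rellich's identity reads
$$\begin{aligned}\operatorname{div}\big((a\nabla f\cdot\nabla f)X-2(Xf)a\nabla f\big)={}&(\operatorname{div}X)\,a\nabla f\cdot\nabla f+(Xa)\nabla f\cdot\nabla f\\&-2a_{ij}\,\partial_iX^k\,\partial_jf\,\partial_kf-2(Xf)\operatorname{div}(a\nabla f).\end{aligned}\tag{3}$$

## 2. The frequency

For $x\in\overline B_{1/2}$ put
$$\mathcal E(x,\rho)=x+A(x)^{1/2}\overline B_\rho,\qquad v(z)=u(x+A(x)^{1/2}z)-u(x).$$
Then $\operatorname{div}(a\nabla v)+\tilde b\cdot\nabla v=0$, with $a(0)=\mathrm{Id}$ and $|\nabla a|+|\tilde b|\le C$. Let $\mu=az\cdot z/|z|^2$ and $Z=az/\mu$. Then $\mu=1+O(|z|)$, $Z\cdot z=|z|^2$ and $\nabla Z=\mathrm{Id}+O(|z|)$.

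With $\langle f,g\rangle=\rho^{1-n}\int_{\partial B_\rho}\mu fg$, define
$$H=\langle v,v\rangle,\qquad I=\langle v,Zv\rangle,\qquad J=\langle Zv,Zv\rangle.$$
The maximum principle and unique continuation give $H>0$. Set
$$M=\tfrac12\log H,\qquad\beta=\frac IH,\qquad V=\frac JH-\beta^2=\frac{\langle Zv-\beta v,Zv-\beta v\rangle}H.$$
These are functions of $(x,\rho)$. A dot denotes $\rho\,\partial_\rho$. We need the Garofalo–Lin monotonicity formula [GL] with its remainder term.

**Lemma 3.** *There are $r_0,C_0>0$ such that, for $\rho\le r_0$, the frequency $N=e^{C_0\rho}(1+\beta)-1$ satisfies*
$$N\ge1,\qquad\dot N\ge V\ge0,\qquad\beta=(1+O(\rho))N,\qquad\dot M=(1+O(\rho))N.$$

*Proof.* Differentiating $H=\rho^{-n}\int_{B_\rho}\operatorname{div}(v^2az)$ gives $\dot H=2I+O(\rho)H$. Put
$$D=\rho^{2-n}\int_{B_\rho}a\nabla v\cdot\nabla v,\qquad Q=\rho^{3-n}\int_{\partial B_\rho}a\nabla v\cdot\nabla v.$$
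Identity (3) with $X=Z$ gives $Q=2J+(n-2+O(\rho))D$. The equation and the Poincaré inequality $\rho^{-n}\int_{B_\rho}v^2\le C(H+D)$ give
$$I=D-\rho^{2-n}\int_{B_\rho}v\,\tilde b\cdot\nabla v=D+O(\rho)(H+D).$$
For small $\rho$, therefore, $\beta\ge-C\rho$ and $D/H\le C(1+\beta)$. Also
$$\dot I=(2-n)I+Q+O(\rho)\sqrt{HQ}=2J+O(\rho)\big(H+D+\sqrt{HJ}\big).$$
Hence
$$\dot\beta=2V+O(\rho)(1+\beta+\sqrt V)\ge V-C_0\rho(1+\beta),$$
which gives $\dot N\ge V$.

Since $\dot M=\beta+O(\rho)$, we have $M/\log\rho\to N(x,0+)$ as $\rho\to0$. Since $|v|\le C|z|$, this limit is at least $1$. So $N\ge1$, and the remaining claims follow. ∎

We decrease $r_0$ so that $N/2\le\dot M\le2N$ and $M\le0$ for $\rho\le r_0$. Put
$$G(x,\rho)=\log\Big(\rho\sup_{\mathcal E(x,\rho)}|\nabla u|\Big).$$

**Lemma 4.** *For $\rho\le r_0/2$,*
$$M(x,\rho)-C\le G(x,\rho)\le\min\big\{M(x,2\rho)+C,\ M(x,\rho)+C\log(2N(x,2\rho))\big\},\tag{4}$$
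$$N(x,\rho)\le C\mathcal D,\qquad M(x,\rho)\ge-C\mathcal D\log(1/\rho).\tag{5}$$

*Proof.* The lower bound in (4) follows from $v(0)=0$. Since $M$ is increasing, interior estimates give
$$G(x,\rho)\le M(x,(1+t)\rho)+C\log(2/t)\qquad(0<t\le1).$$
Taking $t=1$ and $t=1/N(x,2\rho)$ proves (4).

Let $\phi(x)=-M(x,r_0/2)$. Since $M(x,r_0)\le0$, we have $1\le N(x,r_0/2)\le3\phi(x)$. Hence $M(x,\rho)\ge-C\phi(x)\log(1/\rho)$, and it suffices to prove $\phi\le C\mathcal D$.

By (4), this holds at a maximum point of $|\nabla u|$ on $\overline B_{1/2}$. If $c$ is small and $|x-y|\le cr_0$, then $\mathcal E(x,cr_0)\subset\mathcal E(y,r_0/4)$. So (4) gives $\phi(y)\le C-M(x,cr_0)\le C\phi(x)$. A chain of boundedly many points completes the proof. ∎

**Lemma 5.** *Let $K\ge10$, $\rho\le r_0/2$ and $N(x,2\rho)\le K$. Put $U(z)=e^{-M(x,\rho)}v(\rho z)$ and $B'=B_{1+4/K}$. There is a harmonic function $h$ on $B'$ with*
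$$\|U\|_{C^1(B')}\le K^C,\qquad\|U-h\|_{C^1(B')}\le K^C\rho.\tag{6}$$
*Moreover,*
$$V(x,\rho)\ge\tfrac12\operatorname{dist}(N(x,\rho),\mathbb Z)-K^C\rho.\tag{7}$$
*If $N(x,2\rho)\le3/2$ and $\rho\le c$, then*
$$|\nabla u(x)|\ge c\rho^{-1}e^{M(x,\rho)}.\tag{8}$$

*Proof.* Lemma 3 gives $\|U\|_{L^2(B_{1+6/K})}\le C$. So the $C^1$ and $W^{2,2n}$ norms of $U$ on $B'$ are at most $K^C$. The equation then gives $\|\Delta U\|_{L^{2n}(B')}\le K^C\rho$. Subtracting from $U$ the Newtonian potential of $\mathbf 1_{B'}\Delta U$ produces $h$ and proves (6).

Expand $h=\sum h_j$ in homogeneous harmonic polynomials and put $\pi_j=\|h_j\|^2_{L^2(\partial B_1)}$. By (6), up to errors $O(K^C\rho)$,
$$\pi_0=0,\qquad\sum\pi_j=1,\qquad\sum j\pi_j=N,\qquad\sum j^2\pi_j=V+N^2.\tag{9}$$
With $d=\lfloor N\rfloor$ we get
$$0\le\sum(j-d)(j-d-1)\pi_j=V-(N-d)(d+1-N)+O(K^C\rho),$$
which implies (7).

For (8), take $K=10$. Then $\sum(j-2)\pi_j\le-\frac12+O(\rho)$, so $\pi_1\ge\frac12-O(\rho)$. Thus $|\nabla U(0)|\ge c$. ∎

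The drop of the frequency between integers, quantified in (7), is also a key idea in [NV1].

## 3. Homogeneous growth cannot concentrate on a line

Write $z=(z',z_n)\in\mathbb R^{n-1}\times\mathbb R$.

**Lemma 6.** *There are $\kappa_0,C>0$, depending only on $n$, with the following property. Let $\tau\ge1$, $\eta\ge\tau^{-1}\log(2\tau)$ and $0<\kappa\le\kappa_0$. Suppose*
$$LU:=\operatorname{div}(a\nabla U)+\tilde b\cdot\nabla U=0\ \text{ in }B_3,\qquad|a-\mathrm{Id}|+|\nabla a|+|\tilde b|\le\eta,$$
*with $a$ symmetric. Suppose $\varphi=\tau^{-1}\log|\nabla U|$ satisfies*
$$\varphi(z)\le\log|z|-\kappa|z'|+\eta\qquad(\tfrac12\le|z|\le2),$$
*and $\varphi(z_*)\ge-\eta$ at some point with $\frac12\le|z_*|\le1$. Then $\kappa\le C\eta$.*

*Proof.* We may assume that $\eta/\kappa$ is smaller than any given dimensional constant. Then $\kappa\tau$ is large. The hypotheses give $|z_*'|\le2\eta/\kappa$ and $|z_*|\ge e^{-2\eta}$. After a reflection, $|z_*-e_n|\le C\eta/\kappa$.

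**Step 1: the weight.** Put $\theta=1/20$. On $\overline B(e_n,3\theta)$ define
$$\psi_0=\log|z|-3\kappa|z'|^2,\qquad\psi=\psi_0+\kappa|z-e_n|^2,\qquad\nu=\nabla\psi/|\nabla\psi|.$$
On this ball $\varphi\le\psi_0+\eta$.

Let $\omega=z/|z|$, so that $|\nu-\omega|\le C\kappa$. The Hessian of $\log|z|$ is $|z|^{-2}(\mathrm{Id}-2\omega\otimes\omega)$. Its trace on any $2$-plane containing $\nu$ is at most $C\kappa^2$. The Hessian of $\psi-\log|z|$ is $\kappa\operatorname{diag}(-4,\dots,-4,2)$, whose trace on any $2$-plane is at most $-2\kappa$. For small $\kappa_0$, therefore,
$$\psi''(\nu,\nu)+\psi''(\xi,\xi)\le-\kappa\qquad(\xi\perp\nu,\ |\xi|=1).\tag{10}$$

**Step 2: the Carleman estimate.** Let $f\in W^{2,2}$ have compact support in $B(e_n,\theta)$. Write $\|\cdot\|$ for the $L^2$ norm and $\|f\|_\tau^2=\|\nabla f\|^2+\tau^2\|f\|^2$. Put $X=a\nabla\psi$ and $\gamma=-\psi''(\nu,\nu)-\kappa/2$. Define
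$$Pf=e^{-\tau\psi}L(e^{\tau\psi}f),\qquad Sf=\operatorname{div}(a\nabla f)+\tau^2(X\psi)f,\qquad Tf=2Xf+(\Delta\psi-2\gamma)f.$$
Then $\|Pf-Sf-\tau Tf\|\le C\|f\|_\tau$.

Use (3), integration by parts and $\tau^{-1}\le2\eta$. Up to errors $O(\eta)\|f\|_\tau^2$,
$$\int Sf\cdot2Xf=\int\Delta\psi\,\big(|\nabla f|^2-\tau^2|\nabla\psi|^2f^2\big)-2\psi''(\nabla f,\nabla f)-2\tau^2\psi''(\nabla\psi,\nabla\psi)f^2,$$
$$\int Sf\cdot(\Delta\psi-2\gamma)f=-\int(\Delta\psi-2\gamma)\big(|\nabla f|^2-\tau^2|\nabla\psi|^2f^2\big).$$
Only first derivatives of $a$ enter these errors. Adding,
$$\int Sf\,Tf=\int\Big(2\gamma|\nabla f|^2-2\psi''(\nabla f,\nabla f)+\kappa\tau^2|\nabla\psi|^2f^2\Big)+O(\eta)\|f\|_\tau^2.$$

By (10), the first two terms of the integrand sum to at least $\kappa|\nabla f|^2-C|\partial_\nu f||\nabla f|$. Also $|\partial_\nu f|\le C(|Tf|+|f|+\eta|\nabla f|)$. Since $\eta/\kappa$ is small,
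$$\int Sf\,Tf\ge c\kappa\|f\|_\tau^2-C\|Tf\|\|f\|_\tau.$$
Consequently
$$\|Sf+\tau Tf\|^2\ge2\tau\int Sf\,Tf+\tau^2\|Tf\|^2\ge(2c\kappa\tau-C)\|f\|_\tau^2.$$
As $\kappa\tau$ is large, we conclude that $\|f\|_\tau\le\|Pf\|$.

**Step 3: application.** Let $z_0=(1-3\theta)e_n$ and $\widetilde U=U-U(z_0)$. For $z\in B(e_n,\theta)$, the vector $z-z_0$ makes an angle less than $\pi/6$ with $e_n$. So does $\nabla\psi_0$ along the segment $[z_0,z]$. Thus $\psi_0$ increases along this segment, and
$$|\widetilde U|+|\nabla\widetilde U|\le2e^{\tau(\psi_0+\eta)}\quad\text{on }B(e_n,\theta).$$

Take $f=e^{-\tau\psi}\chi\widetilde U$, where $\chi\in C_c^\infty(B(e_n,\theta))$ equals $1$ on $B(e_n,\theta/2)$. On the support of $\nabla\chi$ we have $\psi-\psi_0\ge\kappa\theta^2/4$. So Step 2 gives
$$\|f\|\le Ce^{\tau(\eta-\kappa\theta^2/4)}.$$
The interior estimate on $B(z_*,1/\tau)\subset B(e_n,\theta/2)$ gives $|\nabla U(z_*)|\le C\tau^{1+n/2}e^{\tau\psi(z_*)}\|f\|$. Hence
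$$-\eta\le\varphi(z_*)\le\psi(z_*)-\kappa\theta^2/4+C\eta.$$
Finally $\psi(z_*)\le\kappa|z_*-e_n|^2\le C\eta$, so $\kappa\le C\eta$. ∎

## 4. Points of nearly constant frequency are nearly $(n-2)$-planar

For $x_1,\dots,x_n\in\mathbb R^n$, let $\sigma(x_1,\dots,x_n)$ be the inradius of the $(n-1)$-simplex they span, measured within its hyperplane. Set $\sigma=0$ if the simplex is degenerate.

Let $K\ge K_0(n,\Lambda)$ be large. For $0<\ell\le K^{-5}$ put
$$W(x,\ell)=\log\frac{N(x,K^4\ell)}{N(x,\ell)}\ge0.$$

**Proposition 7.** *Let $x_1,\dots,x_n\in\overline B_{1/2}$ have diameter at most $\ell\le K^{-5}$. Put $\sigma=\sigma(x_1,\dots,x_n)$, $W=\max_iW(x_i,\ell)$ and $\tau=N(x_1,\ell)$.*

**(a)** *We have*
$$\sigma^2\le C\ell^2\Big(W\log K+\frac{\log2\tau}\tau+\frac1K\Big).$$

**(b)** *If $\tau\ge3/2$ and $N(x_i,K^4\ell)\le K$ for all $i$, then $\sigma^2\le K^C\ell^2(W+\ell)$.*

*Proof of (a).* Let $\eta$ be the expression in parentheses. Since $\sigma\le\ell$, we may assume that $\eta$ is small and $\sigma>0$. Let $\mathcal T$ be the simplex.

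**Step 1: comparing centres.** For $x,y\in\mathcal T$ and $\rho\le r_0$, the Lipschitz continuity of $A^{-1/2}$ gives $\mathcal E(x,\rho)\subset\mathcal E(y,\rho+C\ell)$. By (4), $M(x,\rho)\le M(y,4\rho)+C$ for $C\ell\le\rho\le r_0/4$. Hence, for $\rho=K^3\ell$ and every $y\in\mathcal T$,
$$N(y,\rho)\le C\big(M(y,2\rho)-M(y,\rho)\big)\le C\big(M(x_1,8\rho)-M(x_1,\rho/4)+1\big)\le C\tau.$$
By monotonicity the same bound holds at smaller radii. The inclusion and the second upper bound in (4) now give
$$|M(x,\rho)-M(y,\rho)|\le C\tau/K+C\log2\tau\le C\eta\tau\qquad(K\ell\le\rho\le K^2\ell).\tag{11}$$

For $0\le s\le2\log K$ define
$$\phi_y(s)=\tau^{-1}\big(M(y,\ell e^s)-M(x_1,\ell)\big)-s.$$
Then $\phi_y'(s)=\tau^{-1}N(y,\ell e^s)-1+O(\ell e^s)$. Up to uniform errors $O(\eta)$, it follows that every $\phi_y$ is convex, every $\phi_{x_i}$ is affine, and $\phi_{x_1}$ is zero.

By (11), every $\phi_y$ is $O(\eta)$ on $[\log K,2\log K]$. Extrapolating to the left gives
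$$|\phi_{x_i}|\le C\eta,\qquad\phi_y\ge-C\eta\quad(y\in\mathcal T)\qquad\text{on }[0,2\log K].\tag{12}$$

**Step 2: rescaling.** Let $o$ be the incentre of $\mathcal T$ and put $R=\ell/\sqrt\eta$. Then $4\ell\le R\le\sqrt K\ell$. Use coordinates $y=o+RA(o)^{1/2}Oz$, with $O$ orthogonal and chosen so that $\mathcal T$ lies in $\{z_n=0\}$.

The vertices become points $\zeta_i$ with $|\zeta_i|\le C\sqrt\eta$. Their convex hull contains the $(n-1)$-dimensional disc about $0$ of radius $4\kappa$, where $\kappa=c\sigma/R\le\kappa_0$.

Put
$$U(z)=e^{-M(x_1,\ell)}(\ell/R)^\tau u(y),\qquad\varphi=\tau^{-1}\log|\nabla U|.$$
The equation for $U$ has $|a-\mathrm{Id}|+|\nabla a|+|\tilde b|\le CR\le C\eta$ on $B_3$.

For $|z|\le2$, the point $y$ lies in $\mathcal E(x_i,\rho)$ with $\rho=(1+C\ell)R\max\{|z-\zeta_i|,\frac14\}$. So (4) and (12) give
$$\varphi(z)\le\log\max\{|z-\zeta_i|,\tfrac14\}+C\eta\qquad\text{for every }i.\tag{13}$$
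For each $z$, some vertex satisfies $z\cdot\zeta_i\ge4\kappa|z'|$. For that vertex, $|z-\zeta_i|^2\le|z|^2-8\kappa|z'|+C\eta$. Therefore
$$\varphi(z)\le\log|z|-\kappa|z'|+C\eta\qquad(\tfrac12\le|z|\le2).$$

On the other hand, (4) and the lower bound for $\phi_o$ in (12) give a point $|z_*|\le1$ with $\varphi(z_*)\ge-C\eta$. By (13), $|z_*|\ge\frac12$. Lemma 6, with $C\eta$ in place of $\eta$, yields $\kappa\le C\eta$. Thus $\sigma\le C\eta R=C\sqrt\eta\,\ell$. ∎

*Proof of (b).* Put $\epsilon=\sqrt{W+\ell}$. Since $\sigma\le\ell$, we may assume that $\epsilon$ is smaller than any fixed negative power of $K$.

Apply Lemma 5 at $x_1$ with $\rho=K^2\ell$, obtaining $U$ and $h=\sum h_j$. Write $x_i=x_1+\rho A(x_1)^{1/2}\zeta_i$, so that $\zeta_1=0$ and $|\zeta_i|\le CK^{-2}$.

We have $N(x_i,K^4\ell)-N(x_i,\ell)\le KW$ and $\dot N\ge V$. So there are radii
$$\rho_i\in[(1+2/K)\rho,(1+3/K)\rho]\quad\text{with}\quad V(x_i,\rho_i)\le CK^2W.$$
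In the coordinates of $U$, the set $\mathcal E(x_i,\rho_i)$ is an ellipsoid $\mathcal E_i$ with $B_{1+1/K}\subset\mathcal E_i\subset B'$.

Put $\beta_i=\beta(x_i,\rho_i)$ and consider the harmonic functions
$$g_i=(z-\zeta_i)\cdot\nabla h-\beta_i\big(h-U(\zeta_i)\big).$$
In these coordinates, the field $Z$ centred at $x_i$ is $z-\zeta_i+O(\rho)$. The definition of $V$ and (6) therefore give $\|g_i\|_{L^2(\partial\mathcal E_i)}\le K^C\epsilon$. The Poisson kernel of $\mathcal E_i$ is bounded by that of the tangent half-space, so
$$\sup_{B_1}|g_i|\le K^C\epsilon.$$

Norms below are in $L^2(\partial B_1)$. Let $d$ be an integer nearest to $\beta_1$. From $g_1=\sum(j-\beta_1)h_j$ and (9) we get
$$\sum_{j\ne d}\|h_j\|^2\le K^C\epsilon^2,\qquad\|h_d\|\ge\tfrac12,\qquad|d-\beta_1|\le K^C\epsilon.$$
Since $3/2\le N(x_1,\rho_1)\le K$, this forces $2\le d\le2K$.

The component of $g_i$ of degree $d-1\ge1$ is $(d-1-\beta_i)h_{d-1}-\zeta_i\cdot\nabla h_d$. Hence $\|\zeta_i\cdot\nabla h_d\|\le K^C\epsilon$. Rotate so that all $\zeta_i$ lie in $\{z_n=0\}$. Their convex hull contains a disc of radius $c\sigma/\rho$, so
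$$(\sigma/\rho)\,\|\partial_jh_d\|\le K^C\epsilon\qquad(j<n).$$

Finally we use three facts: $d(d-1)h_d=h_d''(z,z)$; $\partial_n^2h_d=-\sum_{j<n}\partial_j^2h_d$; and $\|\nabla P\|^2=q(2q+n-2)\|P\|^2$ for a homogeneous harmonic polynomial $P$ of degree $q$. They give
$$\tfrac12\le\|h_d\|\le C\sum_{j<n}\|\nabla\partial_jh_d\|\le CK\sum_{j<n}\|\partial_jh_d\|.$$
Thus $\sigma\le K^C\epsilon\ell$. ∎

## 5. A packing lemma

**Lemma 8.** *Let $k\ge3$ and $r=e^{-k}$. Let $F\subset B_1$ be a nonempty $r$-separated set. Suppose a measurable function $w:F\times(0,\infty)\to[0,\infty)$ satisfies*
$$\sigma(x_1,\dots,x_n)^2\le\ell^2\sum_iw(x_i,\ell)\tag{14}$$
*whenever $x_1,\dots,x_n\in F$ have diameter at most $\ell$. Suppose also that $\int_0^\infty w(x,\ell)\,d\ell/\ell\le\Gamma$ for every $x\in F$. Then*
$$\log\#F\le(n-2)k+C+C\Gamma\log^2k.$$

*Proof.* **Step 1: entropy.** Let $X$ be uniform on $F$, let $\mathcal G$ be an independent standard Gaussian vector, and let $Y=X+\sqrt t\,\mathcal G$. The density $f_t$ of $Y$ solves $\partial_tf=\frac12\Delta f$. Put
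$$\mathcal S(t)=-\int f_t\log f_t,\qquad\mathcal I(t)=\int f_t|\nabla\log f_t|^2.$$
We use the classical identities (see [V])
$$\mathcal S'=\tfrac12\mathcal I,\qquad\mathcal I'=-\int f_t|\nabla^2\log f_t|^2,$$
with the Hilbert–Schmidt norm. They follow by integration by parts, which is justified because $f_t$ is a finite Gaussian mixture.

Direct differentiation gives
$$t\nabla^2\log f_t(Y)=\Sigma-\mathrm{Id},\qquad\Sigma=t^{-1}\operatorname{Cov}(X\mid Y).$$
Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $\Sigma$. We claim that
$$|\Sigma-\mathrm{Id}|^2\ge2-C\,\mathbf 1_{\{\lambda_1\le3\}}\lambda_1\cdots\lambda_{n-1}.$$
If $\lambda_1>3$, the left side exceeds $4$. If $n\ge3$ and $\lambda_{n-2}\le1/6$, it is at least $3(5/6)^2>2$. In the remaining case it is at least $2-4\lambda_{n-1}$, and $\lambda_{n-1}\le6^{n-2}\lambda_1\cdots\lambda_{n-1}$. This proves the claim.

Put $q(t)=\mathbb E[\mathbf 1_{\{\lambda_1\le3\}}\lambda_1\cdots\lambda_{n-1}]$. Then $-t^2\mathcal I'(t)\ge2-Cq(t)$. Integrating twice and using $\mathcal I(1)\ge0$,
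$$\mathcal S(1)-\mathcal S(r^2)\ge2k-1-C\int_{r^2}^1q(t)\frac{dt}t.$$
The second moment of $f_1$ is bounded, so $\mathcal S(1)\le C$. Separation gives $f_{r^2}\le Cr^{-n}/\#F$, so $\mathcal S(r^2)\ge\log\#F-nk-C$. Therefore
$$\log\#F\le(n-2)k+C+C\int_{r^2}^1q(t)\frac{dt}t.\tag{15}$$

**Step 2: the bound for $q$.** Given $Y$, draw $X_1,\dots,X_n$ independently from the conditional law of $X$. Put
$$\xi_i=\frac{X_i-\mathbb E[X\mid Y]}{\sqrt t},\qquad\Omega=(\xi_2-\xi_1)\wedge\dots\wedge(\xi_n-\xi_1).$$
Conditionally on $Y$, the $\xi_i$ have mean zero and covariance $\Sigma$. The determinant of the projections of $\xi_2,\dots,\xi_n$ onto the top $n-1$ eigendirections has conditional second moment $(n-1)!\,\lambda_1\cdots\lambda_{n-1}$. Since $\Omega$ is affine in $\xi_1$, Jensen's inequality gives
$$\lambda_1\cdots\lambda_{n-1}\le\mathbb E\big[|\xi_2\wedge\dots\wedge\xi_n|^2\mid Y\big]\le\mathbb E\big[|\Omega|^2\mid Y\big].$$

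The volume of an $(n-1)$-simplex is its inradius times the total area of its faces, divided by $n-1$. Expanding the wedge product for each face, we obtain
$$|\Omega|\le C\sigma(\xi_1,\dots,\xi_n)\prod_j(1+|\xi_j|).$$

Let $L^2=32\log k$. On the event $\max_j|\xi_j|\le L$, hypothesis (14) with $\ell=2L\sqrt t$ gives
$$|\Omega|^2\le CL^4\sum_iw(X_i,2L\sqrt t)\prod_{j\ne i}(1+|\xi_j|)^2.$$
When $\lambda_1\le3$, conditional independence bounds the conditional expectation of the right side by $CL^4\,\mathbb E[w(X,2L\sqrt t)\mid Y]$.

For the complementary event, note that each $\xi_j$ has the law of $\mathbb E[\mathcal G\mid Y]-\mathcal G$. By Jensen's inequality, $\mathbb Ee^{|\xi_j|^2/16}\le\mathbb Ee^{|\mathcal G|^2/4}\le C$. Since $|\Omega|\le C\max_j|\xi_j|^{n-1}$, this event contributes at most $Ce^{-L^2/32}=C/k$. Hence
$$q(t)\le CL^4\,\mathbb E\,w(X,2L\sqrt t)+C/k.$$
The law of $X$ does not depend on $t$, so inserting this in (15) proves the lemma. ∎

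## 6. Proof of Theorem 2

For integers $k\ge k_0$, with $k_0$ large, define
$$F_k=\big\{x\in\overline B_{1/2}:N(x,e^{-k})\ge\max\{3/2,\ \mathcal D/k^2\}\big\}.$$

### The covering bound

Let $r=e^{-k}$ and let $F$ be a maximal $r$-separated subset of $F_k$, which we may assume nonempty. By Lemma 8, it suffices to construct $w$ satisfying (14) with $\Gamma\le C\log^3k$.

Let $C_1$ be a common value for the exponents in (7) and Proposition 7(b). Put
$$K=k^5,\qquad\varepsilon=K^{-C_1-1},\qquad\ell_0=K^{-2C_1-7}.$$
For large $k_0$ we have $r<\ell_0$. By (5), if $\mathcal D<k^4$, then $N(x,\rho)\le K$ for all $x$ and all $\rho\le r_0/2$.

Set $w=0$ for $\ell<r$ and $w=\min\{1,\ell^{-2}\}$ for $\ell>\ell_0$. In these ranges (14) is trivial, and the contribution to $\Gamma$ is $O(\log k)$.

For $r\le\ell\le\ell_0$, call $(x,\ell)$ *quiet* if $\mathcal D<k^4$ and there is an integer $d$ such that
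$$|N(x,\rho)-d|\le\varepsilon\quad\text{for all }\rho\in[\ell,K^4\ell].$$
Otherwise call it *active*. With $W=W(x,\ell)$ and $N=N(x,\ell)$, set
$$w(x,\ell)=C\Big(W\log K+\frac1K\Big)+K^{C_1}(W+\ell)\,\mathbf 1_{\rm quiet}+C\,\frac{\log2N}N\,\mathbf 1_{\rm active}.$$
If one point of a tuple is active, label it $x_1$ and apply Proposition 7(a). If all are quiet, apply Proposition 7(b). This proves (14).

Fix $x\in F$. We integrate the three terms of $w$ over $[r,\ell_0]$ against $d\ell/\ell$. We use the following bound for nondecreasing $g$:
$$\int_{s_0}^{s_1-T}\big(g(s+T)-g(s)\big)\,ds\le T\big(g(s_1)-g(s_0)\big).\tag{16}$$
It will be applied with $g(s)=\log N(x,e^s)$ and $T=4\log K$.

*The first term.* By (5) and the definition of $F_k$, we have $N(x,r_0/2)/N(x,r)\le Ck^2$. So (16) gives $\int W\,d\ell/\ell\le C\log^2k$. The first term contributes at most $C\log^3k+Ck/K$.

*The quiet term.* For each integer $1\le d\le K$, the radii with $|N-d|\le\varepsilon$ form an interval on which $\log N$ varies by at most $2\varepsilon$. By (16), the integral of $W$ over the corresponding quiet scales is at most $8\varepsilon\log K$. The total contribution is at most
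$$K^{C_1}(8K\varepsilon\log K+\ell_0)\le C\log k.$$

*The active term.* If $\mathcal D\ge k^4$, then $N\ge k^2$ throughout. The range has logarithmic length at most $k$, so the contribution is $O(1)$.

Suppose $\mathcal D<k^4$. If $\rho\le K^4\ell_0$ and $\operatorname{dist}(N,\mathbb Z)\ge\varepsilon$, then Lemma 3 and (7) give
$$\dot N\ge\tfrac14\operatorname{dist}(N,\mathbb Z).$$
So the scales with $N\in[d+\varepsilon,d+1-\varepsilon]$ have logarithmic measure at most $C\log(1/\varepsilon)\le C\log K$. In each of the two intervals of scales where $N\in[d,d+\varepsilon]$ or $N\in[d+1-\varepsilon,d+1]$, all scales are quiet except for a final portion of logarithmic length at most $4\log K$.

Thus the active scales with $d\le N<d+1$ have logarithmic measure $O(\log K)$. Their total contribution is at most
$$C\log K\sum_{d=1}^K\frac{\log(2d+2)}d\le C\log^3k.$$

Hence $\Gamma\le C\log^3k$, and the first assertion of Theorem 2 follows.

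### The lower bound

Let $x\in B_{1/2}\setminus\bigcup_{k\ge j}F_k$. There is a first $k_1\ge j$ with $N(x,e^{-k_1})<3/2$. For $j\le k<k_1$ we have $N(x,e^{-k})<\mathcal D/k^2$, and so
$$M(x,e^{-k-1})\ge M(x,e^{-k})-2\mathcal D/k^2.$$
Put $\rho=e^{-k_1}/2$. Summing and using (5),
$$M(x,\rho)\ge M(x,e^{-j})-C\mathcal D\ge-Cj\mathcal D.$$
Now (8) gives $|\nabla u(x)|\ge e^{-C_*j\mathcal D}$. ∎

## 7. Proof of Theorem 1

**Parts (a) and (b).** We may assume $\sup_{B_1}|\nabla u|=1$. Suppose $\mathcal H^\Phi_\infty(E)\ge m$ and that $j\ge k_0$ satisfies
$$\sum_{k\ge j}\Phi(e^{-k})\,e^{(n-2)k+C_*\log^5k}<m.\tag{17}$$
Then $E\not\subset\bigcup_{k\ge j}F_k$. By Theorem 2,
$$\sup_E|\nabla u|\ge e^{-C_*j\mathcal D}=\Big(e^{-1}\sup_{B_{1/2}}|\nabla u|\Big)^{C_*j}.$$
This is (2) with $C=e$ and $\alpha=1/(C_*j)$.

For $\Phi=\Phi_p$, the terms in (17) are $\exp(C_*\log^5k-\log^pk)$. They are summable when $p>5$, which proves (b).

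For $\Phi(r)=r^{n-2+\delta}$, the inequality $\log k\le\log(1+\delta k)+\log(6/\delta)$ gives
$$C_*\log^5k\le\delta k/2+C\log^5(6/\delta).$$
So the sum in (17) is at most $C\delta^{-1}\exp(C\log^5(6/\delta)-\delta j/2)$. Thus (17) holds for some
$$j\le C\delta^{-1}\big(\log^5(6/\delta)+\log^+(1/m)\big),$$
which proves (a).

**Part (c).** We use a classical Cantor set of logarithmic capacity zero. Start from $[0,1/e]$ and repeatedly keep the two end subintervals, so that generation $j$ has $2^j$ intervals of length $l_j=e^{-2^j}$. Call the limit set $\mathcal C$.

The natural measure on $\mathcal C$ gives a ball of radius $r\le1/e$ mass at most $C/\log(1/r)$. Since $\Phi_1(r)=r^{n-2}/\log(1/r)$, the set
$$E=\mathcal C\times\{0\}\times[0,c]^{n-2}\subset B_{1/2}$$
has positive $\Phi_1$-content.

Let $P_j$ be the monic polynomial whose zeros are the $2^j$ left endpoints of generation $j$. For $x\in\mathcal C$ and $1\le i\le j$, exactly $2^{j-i}$ zeros share an interval with $x$ in generation $i-1$ but not in generation $i$. Hence
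$$|P_j(x)|\le\prod_{i=1}^jl_{i-1}^{\,2^{j-i}}=e^{-j2^{j-1}}.$$

Let $u_j$ be the real part of a primitive of $P_j$, evaluated at $x_1+ix_2$. It is harmonic, and $|\nabla u_j|=|P_j|$. Therefore
$$\sup_E|\nabla u_j|\le e^{-j2^{j-1}},\qquad\sup_{B_{1/2}}|\nabla u_j|\ge2^{-2^j},\qquad\sup_{B_1}|\nabla u_j|\le2^{2^j}.$$
These bounds contradict (2) as $j\to\infty$. ∎

## References

[CNV] J. Cheeger, A. Naber, D. Valtorta, *Critical sets of elliptic equations*, Comm. Pure Appl. Math. 68 (2015).

[F] B. Foster, *Results on gradients of harmonic functions on Lipschitz surfaces*, arXiv:2304.11344.

[FG] B. Foster, J. M. Gallegos, *Propagation of smallness near codimension two for gradients of harmonic functions*, arXiv:2508.21214.

[FGJW] B. Foster, J. Greilhuber, X. Jiang, Z. Wang, *Sharp upper bounds for critical sets of harmonic functions*, arXiv:2612.11442.

[GL] N. Garofalo, F.-H. Lin, *Unique continuation for elliptic operators: a geometric-variational approach*, Comm. Pure Appl. Math. 40 (1987).

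[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, Chapter 28.

[L] A. Logunov, *Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure*, Ann. of Math. 187 (2018).

[LM] A. Logunov, E. Malinnikova, *Quantitative propagation of smallness for solutions of elliptic equations*, Proc. ICM 2018; arXiv:1711.10076.

[M] E. Malinnikova, *Propagation of smallness for solutions of generalized Cauchy–Riemann systems*, Proc. Edinb. Math. Soc. 47 (2004).

[NV1] A. Naber, D. Valtorta, *Volume estimates on the critical sets of solutions to elliptic PDEs*, Comm. Pure Appl. Math. 70 (2017).

[NV2] A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

[SZ] Z. Shen, J. Zhuge, *A near-quadratic bound for critical sets of harmonic functions*, arXiv:2611.29500.

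[V] C. Villani, *A short proof of the "concavity of entropy power"*, IEEE Trans. Inform. Theory 46 (2000).

[X] S. Xie, *Observability inequalities for heat equations with critical log-type Hausdorff content*, arXiv:2612.09649.

[Z] Y. Zhu, *Propagation of smallness for solutions of elliptic equations in the plane*, arXiv:2304.09800.
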